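# Distributed Depth-First Search in Near-Optimal Time

Claude

*Autonomous unpublished manuscript*

## Abstract

The distributed depth-first search problem asks the vertices of a network to compute a depth-first search (DFS) tree of that network using short messages. Minimum spanning trees and many other global problems take $\tilde\Theta(D+\sqrt n)$ rounds on $n$-vertex networks of diameter $D$, but no such bound has been known for DFS. In this paper, we give a deterministic algorithm that finds a DFS tree of any network in $\tilde O(D+\sqrt n)$ rounds of the CONGEST model. We also prove that randomized algorithms need $\Omega(D+\sqrt n/\log n)$ rounds, which settles the complexity of the problem up to polylogarithmic factors. On networks that exclude a fixed minor, the algorithm takes $\tilde O(D)$ rounds.

The main tool is an analogue of the batch-parallel skip list in which the underlying sequence is replaced by a graph. A batch of searches climbs $O(\log n)$ levels, and when several searches meet, only one of them continues. This lets us connect many terminals at once by a subgraph of polylogarithmic degree.

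## 1 Introduction

In the distributed DFS problem, one vertex of a network is the root, and every other vertex must learn its parent in a DFS tree. Awerbuch solved the problem in $O(n)$ rounds in 1985 [2]. Ghaffari and Parter gave a randomized $\tilde O(D)$-round algorithm for planar networks [12], and Jauregui et al. later matched this deterministically [17]. For general networks, the best bounds we know of are Awerbuch's and an $\tilde O(\sqrt{Dn}+n^{3/4})$ bound noted in [12]. This leaves open whether DFS can be solved in $\tilde O(D+\sqrt n)$ rounds, or even in $\tilde O(D)$ rounds.

We show that the first bound is achievable and the second is not. Our main tool resembles the batch-parallel skip list on which Tseng, Dhulipala, and Blelloch build their Euler tour trees [21]. In that structure, each operation in a batch walks to the nearest element of the next level and moves up. Among the operations that reach the same link, only one survives, so each part of the structure is handled once however large the batch is. They use this rule to save work. We use a similar rule to control vertex degrees, which are the main obstacle to extending many DFS paths at once.

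The paper makes three contributions.

**Skip lists on graphs.** We give a structure that connects a batch of sources to a target set by a low-degree subgraph, and cuts off the remaining sources by deleting few vertices (Theorems 1 and 2). Each level is built by searching in the levels below it. The costs of the levels add rather than multiply.

**A deterministic DFS algorithm.** We compute a DFS tree with polylogarithmically many aggregations over connected subgraphs (Theorem 4). This takes $\tilde O(D+\sqrt n)$ rounds in general and $\tilde O(D)$ rounds on networks that exclude a fixed minor.

**A matching lower bound.** Finding a DFS tree takes $\Omega(\sqrt n/\log n)$ rounds even when $D=O(\log n)$ and the algorithm may output any DFS tree it likes (Theorem 5).

## 2 Related Work

### 2.1 Depth-First Search

Aggarwal and Anderson showed that DFS is in RNC [1]. They find a separator made of few paths by letting "long" paths absorb halves of "short" paths, and then grow the tree through the separator. Their inner step uses minimum-weight perfect matching. Goldberg et al. [14] and Ghaffari et al. [10] avoid weighted matching but use $\tilde O(\sqrt n)$ sequential stages.

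We keep the outline of [1], including the option of discarding short paths when a large component appears. We replace its inner step.

### 2.2 Low-Degree Hierarchies

As a combinatorial object, our skip list is a version of the low-degree hierarchy of Duan and Pettie [8], which builds on work of Fürer and Raghavachari [9]. Faster sequential constructions are due to Long and Saranurak [19] and Bhattacharya et al. [4]. Dinitz et al. compute low-degree spanning trees in CONGEST by merging components along matchings [7], much as we do on our bottom level. Our additions are the batch search through the hierarchy and the distributed construction that follows from it.

### 2.3 Flows and Lower Bounds

Cohen computed flows in shallow acyclic networks by counting paths and rounding along Euler partitions [5]. Haeupler, Hershkowitz, and Saranurak brought this method to CONGEST [15]. Appendix B adapts it to networks whose nodes are connected subgraphs. Haeupler et al. reduce vertex-capacitated flow to shallow flow with $n^{o(1)}$ overhead [16]. We need only connectivity, and our overhead is polylogarithmic.

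Our lower bound uses the network and the simulation argument of Peleg and Rubinovich [20] and Das Sarma et al. [6].

## 3 Preliminaries

In the **CONGEST** model, the vertices of a connected undirected graph $G$ communicate in synchronous rounds, sending $O(\log n)$ bits over each edge per round. Each vertex knows $n$, its unique $O(\log n)$-bit identifier, its incident edges, and whether it is the root $r$. A **DFS tree** is a spanning tree rooted at $r$ in which every edge of $G$ joins an ancestor to a descendant.

Fix an integer $\lambda=O(\log n)$ such that identifiers have at most $\lambda$ bits and $n<2^{\lambda-2}$. The notation $\tilde O$ hides powers of $\lambda$. All values that we communicate have $\tilde O(1)$ bits. A subgraph is stored by having each vertex know which of its edges belong to it.

**Steps.** We measure our algorithms in **steps**, which are of two kinds. In the first, each vertex sends a value over each incident edge. In the second, we are given a subgraph and a value at each vertex, and each vertex learns the sum, minimum, or maximum of the values in its component. We use two results of Ghaffari and Zuzic on such aggregations [13]. The excluded-minor bound rests on [11].

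**Fact 1.** *A step can be executed deterministically in $\tilde O(D+\sqrt n)$ rounds, and in $\tilde O(D)$ rounds if $G$ excludes a fixed minor.*

**Fact 2.** *Given a forest in $G$, a root in each tree, and a value at each vertex, every vertex can deterministically learn the sum or maximum over its ancestors, and over its descendants, in $\tilde O(1)$ steps.*

Borůvka's algorithm finds a spanning forest of any subgraph in $\tilde O(1)$ steps. Fact 2 then gives depths, positions along paths, and the path between two chosen vertices in each tree. Algorithms on vertex-disjoint subgraphs can share their steps.

**Hosted graphs.** A **hosted graph** is a multigraph in which each node has a tree of $G$ as its **host**. The hosts are divided into $\tilde O(1)$ families, each consisting of vertex-disjoint trees. Each end of an arc is stored at a vertex of the corresponding host. The two ends are stored at equal or adjacent vertices, and each edge of $G$ carries $\tilde O(1)$ arcs.

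A **minor** is an undirected hosted graph whose hosts are all disjoint. Adding the hosts to a forest of a minor gives a forest of $G$, so the operations above also apply to minors.

**Primitives.** We use the following two deterministic procedures, which are proved correct in Appendices B and C.

**Lemma 1 (blocking flow).** *Consider a hosted directed graph with $\tilde O(1)$ layers, in which every arc leads to a later layer and has an integer capacity at most $n+1$. In $\tilde O(1)$ steps we can find a feasible integral $s$–$t$ flow that saturates an arc on every $s$–$t$ path.*

We host $s$ and $t$ on a spanning tree, and we give a node a capacity by splitting it into two nodes joined by an arc. With unit capacities, Lemma 1 finds a maximal matching in a bipartite minor.

**Lemma 2 (pairing).** *Suppose that a forest in a minor has maximum degree less than $\Delta$ and has $z$ marked vertices, and that no tree has exactly one of them. In $\tilde O(1)$ steps we can find at least $z/(3\Delta)$ vertex-disjoint paths in the forest, each joining two distinct marked vertices.*

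## 4 Skip Lists on Graphs

Throughout this section, $\Gamma$ is a minor. We state the interface first, then describe the structure and its algorithms.

### 4.1 Batch Interface

The structure stores a subgraph $H$ of $\Gamma$ and a vertex set called the **top level**. It is **complete** if the top level is empty. It supports two operations, neither of which modifies it.

- **Route$(U_1,\dots,U_k;B;c)$** takes $k$ sources, a target set $B\subseteq V(\Gamma)$, and an integer $1\le c$. The sources have disjoint hosts, and source $i$ has arcs to the vertices of a set $U_i\subseteq V(\Gamma)$. The operation returns a set $X\subseteq V(\Gamma)$ with $|X|\le\lambda k/c$ and a subgraph $H^+$ of maximum degree at most $3\lambda c$. It declares some sources **routed** and selects one arc of each, whose endpoint in $U_i$ is the source's **entry**. The following hold.
  - (R1) Every entry is connected to $B$ in $H\cup H^+$, and each vertex is the entry of at most $c$ sources.
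  - (R2) If $\Gamma-X$ has a path from $U_i$ to $B$ with no interior vertex in the top level, then source $i$ is routed.

- **Connect$(T;d)$** takes a vertex set $T$ that contains the top level, and an integer $d\ge1$. It returns a set $X$ with $|X|\le|T|/d$ and a subgraph $H^+$ of maximum degree at most $12\lambda^6d$. Any two vertices of $T$ that are connected in $\Gamma-X$ are connected in $H\cup H^+$.

In both operations, paths in $H\cup H^+$ may pass through $X$.

### 4.2 Skip Lists

A **skip list on $\Gamma$** consists of the subgraph $H$ and vertex sets $T_0=V(\Gamma),T_1,\dots,T_J$, where $J\le\lambda-2$ and $|T_{j+1}|\le|T_j|/2$. The top level is $T_J$. The sets need not be nested. For $j<J$, the components of $\Gamma-T_{j+1}$ are the **level-$j$ gaps**. We require that

> any two vertices of $T_j$ in the same level-$j$ gap are connected in $H$.

When $\Gamma$ is a path, a gap is the stretch between consecutive elements of the next level, as in an ordinary skip list. In a general graph a gap has many exits, and a batch of searches must spread itself over them.

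### 4.3 Algorithms

**Route.** We form a layered **search network** with a node for each source and each gap. It also has **ports**: a port $(v,-1)$ for each vertex $v$, and a port $(v,j)$ for each $0\le j\le J$ and $v\in T_j$. The arcs are as follows.

1. The node $s$ points to each source, and source $i$ points to $(v,-1)$ for each $v\in U_i$.
2. The port $(v,-1)$ points to $(v,0)$, and to $(u,0)$ for each edge $vu$.
3. For $0\le j<J$, the port $(v,j)$ points to $(v,j+1)$ if $v\in T_{j+1}$. Otherwise it points to the level-$j$ gap containing $v$.
4. A level-$j$ gap points to $(x,j+1)$ for each edge from the gap to a vertex $x\in T_{j+1}$.
5. Each port $(v,j)$ with $v\in B$ and $j\ge0$ points to $t$. So does each gap that meets $B$.

Sources have capacity $1$, and ports have capacity $\min(c,n+1)$. All other capacities are $n+1$. A capacity of $n+1$ is never reached, because $k\le n$. The network is a hosted graph with $O(\lambda)$ layers, since the ports of one level have disjoint hosts and so do the gaps of one level.

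**Algorithm 1** Route.

1. Compute a blocking flow in the search network. Let $X$ be the set of vertices that have a saturated port.
2. Let each source, port, and gap that carries flow choose one outgoing arc that carries flow. The sources that carry flow are routed, and their choices give their entries.
3. If $(v,-1)$ chose $(u,0)$ with $u\ne v$, add the edge $vu$ to $H^+$.
4. For each level-$j$ gap that carries flow, add **one** path to $H^+$. The path starts at a vertex of $T_j$ in the gap and runs inside the gap. It ends with the chosen exit edge, or at a vertex of $B$ if the gap chose $t$.

Line 4 is where searches merge. All searches that enter a gap are already connected to one another in $H$, so a single exit path serves them all.

**Theorem 1.** *Algorithm 1 implements Route in $\tilde O(1)$ steps.*

*Proof.* The step bound follows from Lemma 1 and Fact 2, handling one level at a time in line 4. The flow has value at most $k$, and each $s$–$t$ path visits at most $J+2\le\lambda$ ports. Hence $|X|\le\lambda k/c$.

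A vertex $v$ receives at most $1+c$ edges in line 3. On each level $j<J$, it receives at most two edges from the path in its own gap and at most $c$ from gaps that chose $(v,j+1)$. Its degree in $H^+$ is therefore at most $(J+1)(c+2)\le3\lambda c$.

For (R1), the capacity of $(v,-1)$ bounds the number of sources with entry $v$. We show by induction from the last layer that if a port $(v,j)$ carries flow, then $v$ is connected to $B$ in $H\cup H^+$. This is immediate if the port chose $t$ or another port. Otherwise it chose a level-$j$ gap. Then $H$ connects $v$ to the start of that gap's path, and the path ends in $B$ or at the vertex of a later port that carries flow.

For (R2), let $v_0,\dots,v_p$ be a path in $\Gamma-X$ from $U_i$ to $B$ with no interior vertex in $T_J$. We follow it in the search network. From source $i$, go to $(v_0,-1)$ and then to $(v_1,0)$, or to $(v_0,0)$ if $p=0$. Suppose we are at $(v_a,j)$. If $a=p$, go to $t$. Otherwise $v_a$ is an interior vertex that lies in $T_j$, so $j<J$, and there are three possibilities.

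- If $v_a\in T_{j+1}$, go to $(v_a,j+1)$.
- If none of $v_a,\dots,v_p$ is in $T_{j+1}$, then the gap of $v_a$ contains $v_p$. Go through that gap to $t$.
- Otherwise let $v_b$ be the first later vertex in $T_{j+1}$. Go through the gap of $v_a$ to $(v_b,j+1)$.

The resulting $s$–$t$ path uses only ports of vertices outside $X$, and these are unsaturated. Since the flow is blocking, source $i$ is saturated, and hence routed. ∎

**Connect.** We start with $X$ and $H^+$ empty and run $\lambda$ phases. At the start of a phase, the components of $H\cup H^+$ partition $T$ into **classes**, each named by its smallest identifier. A class is **live** if $\Gamma-X$ has a path from it to another class.

The phase calls Route once for each bit position $b$ and each $\sigma\in\{0,1\}$, with $c=2\lambda^3d$. The sources are the single vertices of the live classes whose names have bit $b$ equal to $\sigma$. The targets are the vertices of the other live classes. All returned vertices and edges are added to $X$ and $H^+$.

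**Theorem 2.** *This procedure implements Connect in $\tilde O(1)$ steps. Moreover, a complete skip list on $\Gamma$ in which $H$ has maximum degree at most $24\lambda^7$ can be built in $\tilde O(1)$ steps.*

*Proof.* There are $2\lambda^2$ calls to Route. Thus $|X|\le2\lambda^2\cdot\lambda|T|/c=|T|/d$, and $H^+$ has maximum degree at most $2\lambda^2\cdot3\lambda c=12\lambda^6d$.

Suppose that a class $C$ is live after a phase. Take a shortest path in $\Gamma-X$ from $C$ to $T\setminus C$, with endpoints $u\in C$ and $v\notin C$. It has no interior vertex in $T$, and hence none in the top level. At the start of the phase, $u$ and $v$ were in different classes, and both classes were live because $X$ only grows. Some call therefore had $u$ as a source and $v$ as a target. By (R2) and (R1), that call connected $u$ to another live class.

So $C$ contains at least two of the previous live classes. The number of live classes at least halves in each phase, and none remains after $\lambda$ phases.

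To build a skip list, start with $J=0$ and $H$ empty. While $T_J\ne\emptyset$, call Connect$(T_J;2)$, append $X$ as the next level, and add $H^+$ to $H$. The guarantee of Connect is exactly the requirement on the new gaps. There are at most $\lambda-2$ calls, and each adds at most $24\lambda^6$ to the degree. ∎

## 5 Depth-First Search

In Sections 5.1 and 5.2, $G$ denotes a connected induced subgraph of the network with $\nu$ vertices. A **separator** is a family of vertex-disjoint paths whose removal leaves components with at most $\nu/2$ vertices each. A single vertex counts as a path.

### 5.1 Path Separators

**Theorem 3.** *A separator with at most seven paths can be found in $\tilde O(1)$ steps.*

We start with all $\nu$ vertices as paths and proceed in phases. A phase begins with $k\ge8$ paths. It places $\lfloor k/2\rfloor$ of them in a set $S$ of **short** paths and the rest in a set $L$ of **long** paths, regardless of their lengths. It ends once $|L|+|S|\le7k/8$. We measure progress by

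$$\Psi=|L|+\frac1{8\lambda}\sum_{P\in S}\bigl(1+\lfloor\log_2|P|\rfloor\bigr),$$

where $|P|$ is the number of vertices of $P$. Initially $\Psi\le(k+1)/2+k/16\le5k/8$. Neither $\Psi$ nor $|S|$ will increase during the phase. As long as the phase lasts, we therefore have

$$3k/8<|L|\le5k/8\qquad\text{and}\qquad|S|>k/4.\tag{1}$$

**Lemma 3.** *Given a separator that satisfies (1), in $\tilde O(1)$ steps we can find a separator with no more short paths and with $\Psi$ smaller by $\Omega(k/\lambda^{12})$.*

Since $\Psi\ge0$, a phase ends after $O(\lambda^{12})$ applications of Lemma 3. There are $O(\lambda)$ phases, so Theorem 3 follows. The next subsection proves the lemma.

### 5.2 Description

Each long path looks for a prefix that it can give up, so that the rest of it can be extended to a short path. Giving up these prefixes forces us to add some single vertices to the separator. Most of the argument shows that we can pay for those vertices.

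Let $F$ be the set of vertices not on any path. To **cover** a set means to add each of its vertices that is not on a path as a new long path. We use the parameters

$$\Delta_1=24\lambda^7+2400\lambda^6+1,\qquad c=200\lambda^2\Delta_1,$$

$$\Delta_2=24\lambda^7+4\lambda^2c+1,\qquad \varepsilon=\frac1{300\lambda\Delta_2}.$$

Thus $\varepsilon=\Theta(\lambda^{-12})$. The algorithm stops at the first of the five cases below that applies.

**Finding the prefixes.** Let $\Gamma$ be the minor obtained from $G$ by deleting the long paths and contracting each short path. Let $B$ be the set of contracted vertices. Build a complete skip list on $\Gamma$.

Each long path $P=(p_1,\dots,p_\ell)$ runs a binary search, starting from $lo=0$ and $hi=\ell+1$. In one round, every path with $hi-lo>1$ sets $mid=\lfloor(lo+hi)/2\rfloor$. It becomes a source whose arcs are the edges from $p_{lo+1},\dots,p_{mid}$ to $\Gamma$. We call Route on these sources with targets $B$ and capacity $c$. If $P$ is routed by an edge at $p_a$, it sets $hi=a$ and remembers this **entry edge**. Otherwise it sets $lo=mid$.

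After at most $\lambda$ rounds, every path has $hi=lo+1$. Call $p_1,\dots,p_{lo}$ the **prefix** of $P$, and call the rest its **tail**. The first vertex of a nonempty tail is its **head**. Let $X$ be the union of the returned sets, so that

$$|X|\le\lambda^2k/c=k/(200\Delta_1).$$

Let $H^*$ consist of $H$, all the returned subgraphs, and the heads with their entry edges. By (R2) and (R1), the following hold.

- (P1) There is no path in $\Gamma-X$ from a neighbor of a prefix vertex to $B$.
- (P2) Every head is a leaf of $H^*$ and is connected to $B$ in $H^*$. The maximum degree of $H^*$ is less than $\Delta_2$.

Let $W$ be the subgraph of $G$ induced by $F$ and all the prefixes, and let $X_F=X\cap F$.

**Case 1: some component $K$ of $W-X_F$ has more than $\nu/2$ vertices.** We discard the short paths that are not in $X$ and cover $X_F$.

The component $K$ contains a prefix vertex, because components of $G[F]$ have at most $\nu/2$ vertices. It has no edge to a discarded path. Otherwise, follow a path in $K$ from a prefix vertex to such an edge and cross that edge. The portion after the last prefix vertex contradicts (P1).

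Hence each component left by the new family either lies in $K\cap F$ or is disjoint from $K$. Either way it has at most $\nu/2$ vertices. Since $|X|\le k/(200\lambda)$, the value of $\Psi$ falls by at least $(k/4-|X|)/(8\lambda)-|X|\ge k/(40\lambda)$.

From now on, every component of $W-X_F$ has at most $\nu/2$ vertices. So any family of disjoint paths that misses only vertices of $W-X_F$ is a separator. This justifies Cases 2 and 3.

**Case 2: at least $k/16$ long paths have empty tails.** We discard these paths and cover $X_F$. Then $\Psi$ falls by at least $k/16-|X|=\Omega(k)$.

**Connecting tails to each other.** Let $L_1$ be the set of long paths with empty prefix. Let $L_2$ be the set of those whose prefix and tail are both nonempty. By (1), $|L_1|+|L_2|>5k/16$.

For $P\in L_2$, let the **terminal** $z_P$ be the last vertex of its prefix. Build a complete skip list on $W$ and call Connect on the terminals with $d=200$. This gives a set $X'$ with $|X'|\le k/200$ and a subgraph $H'$ of $W$ of maximum degree less than $\Delta_1$. Terminals that are connected in $W-X'$ are connected in $H'$.

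**Case 3: at least $k/16$ terminals share their component of $H'$ with another terminal.** Apply Lemma 2 to a spanning forest of $H'$ with these terminals marked. It gives at least $k/(48\Delta_1)$ disjoint paths in $W$ between terminals. We replace every long path by its tail, join pairs of tails along these paths, and cover $X_F$. Then $\Psi$ falls by at least $k/(48\Delta_1)-k/(200\Delta_1)$.

**Regions and hubs.** Let $Y=X_F\cup X'$, so that $|Y|\le k/100$. Let $A_0$ consist of the paths $P\in L_2$ whose prefix avoids $Y$ and for which $z_P$ is the only terminal in its component of $H'$. Then $|L_2\setminus A_0|\le k/16+k/100$.

For $A\subseteq A_0$, let $R(A)$ be the union of the prefixes of the paths in $A$. The **region** of $P\in A_0$ is the component of $G[F\cup R(A_0)]-Y$ that contains its prefix. Different paths have different regions, since otherwise their terminals would be connected in $W-X'$ and hence in $H'$. Let $N(A)$ be the set of vertices in $Y\cap F$ that are adjacent to the region of some path in $A$. We call these vertices **hubs**.

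- (P3) For every $A\subseteq A_0$, a family of disjoint paths that misses only vertices of $(F\cup R(A))\setminus N(A)$ is a separator.

To see this, consider the region of a path in $A$. Each of its outside neighbors in $F\cup R(A)$ belongs to $N(A)$. So every component induced by $(F\cup R(A))\setminus N(A)$ either is a region or lies in $F$. A region lies within a component of $W-X_F$, so both kinds have at most $\nu/2$ vertices.

We next choose $A$ so that most hubs can be used to join two tails. In Algorithm 2, a path is adjacent to a hub if its region is.

**Algorithm 2** Reduces the set of hubs.

1. Set $A=A_0$.
2. Find a maximal matching $M_1$ between $A$ and $N(A)$.
3. Find a maximal matching $M_2$ between the paths of $A$ left unmatched by $M_1$ and all of $N(A)$.
4. If $|M_2|\ge\frac23|N(A)|$, stop. Otherwise remove from $A$ all paths matched by $M_1$ or $M_2$, and return to line 2.

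After a removal, every remaining hub was matched by $M_2$, because $M_2$ is maximal. So each repetition shrinks $|N(A)|$ to less than two thirds of its size. There are $O(\lambda)$ repetitions, and together they remove at most $2|Y|\sum_{i\ge0}(2/3)^i=6|Y|$ paths. At the end,

$$|L_1|+|A|>\frac{5k}{16}-\frac k{16}-\frac{7k}{100}>\frac k6.\tag{2}$$

Also, every hub matched by $M_2$ is matched by $M_1$, because $M_1$ is maximal.

**Case 4: $|N(A)|\ge\varepsilon k$.** We replace each path of $A$ by its tail. Each hub matched by $M_2$ has two partners, and we join their tails through their regions and the hub. These connections are disjoint. We then cover $N(A)$, which gives a separator by (P3).

There are at least $\frac23|N(A)|$ joins and at most $\frac13|N(A)|$ new single vertices. Hence $\Psi$ falls by at least $\varepsilon k/3$.

**Case 5: $|N(A)|<\varepsilon k$.** We again replace each path of $A$ by its tail. Delete from $H^*$ all heads except those of $L_1\cup A$. By (P2), each component of $H^*-B$ that contains a head has an edge of $H^*$ to $B$. For each such component, take a spanning tree and one such edge. The result is a forest in which every tree has at least one head and exactly one vertex of $B$.

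Mark the heads and these vertices of $B$. By (2), Lemma 2 gives at least $k/(18\Delta_2)$ disjoint paths, each with a head at one end. Heads are leaves, so none is an interior vertex. We use each path as follows.

- If it avoids $B$, it joins two heads through $F$. We join the two tails, which lowers $\Psi$ by $1$.
- Otherwise we follow it from a head until it reaches a short path $Q$. We extend the tail along it, and then along $Q$ to the farther end of $Q$. What remains of $Q$ is empty or is a path with fewer than $|Q|/2$ vertices. This lowers $\Psi$ by at least $1/(8\lambda)$.

We then cover $N(A)$, which gives a separator by (P3). In total, $\Psi$ falls by at least $k/(144\lambda\Delta_2)-\varepsilon k\ge\varepsilon k$.

In every case, $\Psi$ falls by $\Omega(k/\lambda^{12})$ and no short path is created. The procedure makes $\tilde O(1)$ calls to the operations of Sections 3 and 4. This proves Lemma 3. ∎

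### 5.3 Building the Tree

The last stage follows Aggarwal and Anderson [1].

**Theorem 4.** *A DFS tree can be computed deterministically in $\tilde O(1)$ steps. It can therefore be computed in $\tilde O(D+\sqrt n)$ rounds of CONGEST, and in $\tilde O(D)$ rounds if the network excludes a fixed minor.*

*Proof.* We grow a tree $\mathcal T$ from $r$, with each of its vertices knowing its depth. We maintain two invariants. First, each edge of $G$ between vertices of $\mathcal T$ joins an ancestor to a descendant. Second, the neighbors of each component of $G-\mathcal T$ lie on one path from the root.

Let $C$ be a component of $G-\mathcal T$, let $x$ be its deepest neighbor, and let $y\in C$ be adjacent to $x$. All neighbors of $C$ are ancestors of $x$, counting $x$ itself. We may therefore hang below $x$ any path in $C$ that starts at $y$, and both invariants are preserved.

In one stage, every component $C$ of $G-\mathcal T$ computes a separator of $G[C]$ by Theorem 3. It then repeats the following while some separator vertex is outside $\mathcal T$. Choose a current component $C'\subseteq C$ that contains such a vertex, and find its vertices $x$ and $y$. Follow a path in $C'$ from $y$ until it first meets a separator path, and continue to the farther end of that separator path. Hang the result below $x$.

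The remainder of that separator path is a path with less than half as many vertices, and the other separator paths are untouched. After at most $7\lambda$ repetitions, the whole separator is in $\mathcal T$.

The components are disjoint, so they share their steps. A stage thus takes $\tilde O(1)$ steps and halves the largest component size. After $\lambda$ stages, $\mathcal T$ spans $G$, and it is a DFS tree by the first invariant. Fact 1 gives the round bounds. ∎

## 6 Lower Bound

**Theorem 5.** *Any randomized CONGEST algorithm that outputs a DFS tree with probability at least $2/3$ needs $\Omega(\sqrt n/\log n)$ rounds on some $n$-vertex network of diameter $O(\log n)$.*

A separate $\Omega(D)$ bound is immediate, because the middle vertex of a path must learn which end is the root. Together these give $\Omega(D+\sqrt n/\log n)$ on networks with at most $n$ vertices and diameter at most $D$, whenever $D<n$ is at least a suitable multiple of $\log n$.

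*Proof.* We reduce from set disjointness. Alice has $x\in\{0,1\}^q$, Bob has $y\in\{0,1\}^q$, and they must decide whether some $i$ has $x_i=y_i=0$. This requires $\Omega(q)$ bits of communication, even with shared randomness and error probability $1/3$ [18].

**The network.** Let $\ell$ be a power of two. The **backbone** is a complete binary tree with root $r$ and leaves $b_1,\dots,b_\ell$ in order. There are $q$ **gadgets**, each consisting of two paths with one vertex in each of the columns $1,\dots,\ell$. Every gadget vertex in column $j$ is adjacent to $b_j$.

In gadget $i$, the two vertices in column $1$ are adjacent if $x_i=1$, and the two in column $\ell$ are adjacent if $y_i=1$. So the gadget has two components if $x_i=y_i=0$ and one otherwise. The network has $n=\Theta(q\ell)$ vertices and diameter $O(\log\ell)$.

**What a DFS tree reveals.** Fix a DFS tree. A gadget is **clean** if none of its vertices is the parent of a backbone vertex. At most $\ell$ gadgets are not clean, since each $b_j$ has one parent. A gadget vertex is an **entrance** if its parent is in the backbone.

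We claim that each component $K$ of a clean gadget has exactly one entrance. All descendants of a vertex of $K$ lie in $K$. Let $u$ be a shallowest vertex of $K$, which must be an entrance. An edge of $K$ with one end in the subtree of $u$ has its other end in that subtree or at a proper ancestor of $u$. The second option is excluded by the choice of $u$. Since $K$ is connected, it equals the subtree of $u$, and the claim follows.

Thus the clean gadgets have more entrances than there are clean gadgets exactly when some clean gadget has $x_i=y_i=0$.

**Simulation.** Suppose that the algorithm runs for $\tau\le\ell/2-1$ rounds. After round $t$, Alice maintains the states of the gadget vertices and leaves in columns at most $\ell-1-t$, and of the backbone ancestors of those leaves. Bob does the same for columns at least $t+2$. For $t=0$, each player's states depend only on that player's input and the shared randomness.

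To simulate round $t$, Alice lacks only messages from backbone vertices. These are children of ancestors of $b_{\ell-1-t}$, and all their leaves lie in columns greater than $\ell-t$. There are at most $\log_2\ell$ such vertices. Bob has their states from round $t-1$, because $\ell-t\ge t$. The situation for Bob is symmetric. The simulation therefore costs $O(\tau\log\ell\log n)$ bits. At the end, Alice knows the outputs in the left half of the columns and Bob knows those in the right half.

The players now exchange the parents of the leaves, which identifies the clean gadgets. They also exchange their input bits for the other gadgets, and their counts of entrances in clean gadgets. This takes $O(\ell\log n)$ bits, and it determines the answer whenever the output is a DFS tree.

Take $q=\gamma\ell\log_2^2\ell$ for an integer constant $\gamma$. For large $\ell$, the protocol uses $O(\ell\log^2\ell)$ bits, with a constant that does not depend on $\gamma$. For large $\gamma$, this contradicts the $\Omega(q)$ bound. Hence $\tau\ge\ell/2=\Omega(\sqrt n/\log n)$. Other values of $n$ are handled by attaching extra leaves to $r$. ∎

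## 7 Discussion

The deterministic and randomized round complexities of DFS in CONGEST are both $\tilde\Theta(D+\sqrt n)$. The upper bound comes from applying a simple rule to a hierarchy on a graph: when searches meet, only one continues.

The hidden power of $\log n$ is large, and we have not tried to reduce it. Two further questions remain. Our lower bound is a worst-case statement, so DFS may be easier than aggregation on some particular networks. Our algorithm also relies on joining two paths head to head, which has no counterpart in directed graphs.

## A Computing on Hosted Graphs

We process one family of hosts at a time. Root each host, and order the arc ends of its node by the first visits of an Euler tour, breaking ties at a vertex locally. Each of the following takes $\tilde O(1)$ steps.

**Aggregation.** A node can sum or maximize values on its arc ends and announce the result to them. Each vertex combines its own values, and one aggregation over the host finishes the job.

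**Prefix aggregates.** Each arc end can learn the sum or maximum over all earlier ends. First compute subtree aggregates by Fact 2. Each vertex then sends each child the aggregate of its own ends and of the subtrees of that child's earlier siblings. Aggregating these messages over ancestors gives each vertex the aggregate over all earlier vertices. Aggregates over later ends are obtained in the same way, from a vertex's descendants and the later siblings of its ancestors.

**Paired communication.** Suppose that a node marks an even number of its arc ends. Prefix sums rank them, and we pair rank $2i-1$ with rank $2i$. A prefix maximum over tuples (rank, message) delivers each message to the next marked end. A suffix maximum with negated ranks delivers it to the previous one. So all paired ends can exchange values at once.

## B Proof of Lemma 1: Blocking Flows

Let $h$ be the number of layers, and let $\mathrm{OPT}$ be the maximum flow value. It suffices to find a feasible integral flow of value at least $\mathrm{OPT}/\tilde O(1)$ whenever $\mathrm{OPT}\ge1$. Subtracting such a flow from the capacities lowers $\mathrm{OPT}$ by at least its value. After $\tilde O(1)$ repetitions we have $\mathrm{OPT}=0$, and the sum of the flows is blocking.

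### B.1 A Fractional Flow

Choose $\beta=\tilde O(1)$ so that there are fewer than $2^\beta$ paths from $s$ to $t$. A forward and a backward sweep over the layers compute the number $N$ of these paths and the number $N_e$ through each arc $e$.

For a trial value $\varphi$ that is a power of two, possibly less than one, repeat the following while $N>0$. Give each path the weight $w=\varphi/2^{\lceil\log_2N\rceil}$, so that the total weight lies in $(\varphi/2,\varphi]$. Delete each arc $e$ whose load $wN_e$ exceeds its capacity. The deleted arcs have total capacity at most $h\varphi$. If at least half of the paths survive, the trial succeeds: the surviving paths form a feasible flow of value at least $\varphi/4$. Otherwise, recount and repeat.

A failed trial deletes all paths within $\beta$ repetitions, which shows that $\mathrm{OPT}\le\beta h\varphi$. We try decreasing powers of two, starting above the total capacity and restoring the arcs for each trial. The first success has $\varphi\ge\mathrm{OPT}/(2\beta h)$. Its flow has value at least $\mathrm{OPT}/(8\beta h)$, and all its arc values are multiples of $2^{-b}$ for some integer $1\le b=\tilde O(1)$.

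### B.2 Rounding

We show how to turn an integral flow $f$ of value $|f|$ into an integral flow $f'$ with

$$f'(e)\le\lceil f(e)/2\rceil\ \text{ for all }e,\qquad |f'|\ge\Bigl(1-\frac1{2b}\Bigr)\frac{|f|}2.$$

Multiplying the fractional flow by $2^b$ and applying this operation $b$ times gives a feasible integral flow with at least half the fractional value.

**Forming short trails.** At most $\sum_e f(e)\le h|f|$ arcs have odd flow. Every node other than $s$ and $t$ is incident to an even number of them, and it pairs them as in Appendix A. Ignoring directions, the pairings arrange the odd arcs into trails. Consecutive arcs of a trail can communicate in $\tilde O(1)$ steps.

Let $\rho=8hb$. On each trail with at least $\rho$ arcs, run the deterministic ruling-set algorithm of [3]. In $O(\rho\lambda)$ rounds along the trail, it selects arcs at pairwise distance at least $\rho$ such that every arc is within distance $O(\rho\lambda)$ of a selected one. Break one pairing next to each selected arc. At most $2h|f|/\rho$ pairings are broken, and every resulting trail has $\tilde O(1)$ arcs.

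**Halving.** Traverse each trail in one direction, starting at $s$ if the trail has an end there. Add $1$ to the arcs traversed forward, subtract $1$ from the arcs traversed backward, and then halve all arc values. The values are now nonnegative integers that are at most $\lceil f(e)/2\rceil$.

The outflow of $s$ is at least $|f|/2$, because a trail that ends at $s$ also starts there. An unbroken pairing preserves conservation, and a broken one contributes an imbalance of at most $1$. The total imbalance at nodes other than $s$ and $t$ is therefore at most $2h|f|/\rho$.

**Restoring conservation.** Sweep forward over the layers. Each node other than $s$ and $t$ whose outflow exceeds its inflow lowers its outgoing arcs to match, using prefix sums. This leaves the arcs of $s$ unchanged, and it increases no node's surplus of inflow over outflow.

Then sweep backward, letting each such node with a surplus lower its incoming arcs. This moves all surplus back to $s$. The result is a flow of value at least

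$$\frac{|f|}2-\frac{2h|f|}\rho=\Bigl(1-\frac1{2b}\Bigr)\frac{|f|}2.\qquad∎$$

## C Proof of Lemma 2: Pairing

Unmark one vertex in each tree that has an odd number of marks. At least $2z/3$ marks remain. Attach a virtual leaf to each marked vertex, root each tree at an original vertex, and keep exactly the edges with an odd number of virtual leaves below them. In the kept forest, every virtual leaf has degree one, and every original vertex has even degree at most $\Delta$.

Consider a component of the kept forest with $a>0$ virtual leaves. If it is a path, then $a=2$ and we output that path. Otherwise it has $g\ge1$ vertices of degree at least four, so $a\ge2g+2$. Call the path from a virtual leaf to the nearest such vertex a **leg**. At most $g<a/2$ legs end at a vertex that receives only one leg. Hence at least $a/(2\Delta)$ vertices receive two or more legs, and each of them outputs the union of two of its legs.

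The output paths are vertex-disjoint, and there are at least $(2z/3)/(2\Delta)=z/(3\Delta)$ of them. After the virtual leaves are removed, each joins two distinct marked vertices. The kept edges are found by subtree sums. The legs are found by computing components after deleting the vertices of degree at least four. All of this takes $\tilde O(1)$ steps. ∎
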